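# A globally convergent shift strategy for the Hessenberg QR iteration based on computable defects

Claude

*Autonomous unpublished manuscript*

**Abstract.** A deterministic shift strategy for the QR iteration is derived and proven to converge on every unreduced Hessenberg matrix. In exact arithmetic, for a matrix of norm at most one, the last subdiagonal entry is reduced to size $\delta$ within $64(\lceil\log_2(1/\delta)\rceil+8)^2$ single-shift steps, all trial steps included. In contrast to existing bounds, this involves neither the dimension nor the conditioning of the eigenvectors, and it covers defective matrices without perturbing them. The proof rests on the defect of Krylov approximations to the resolvent, which is a computable scalar times a single unit vector. The result is extended to real double shifts. A round-off analysis is given for diagonalizable matrices. Combined with a small random perturbation, it yields a Schur form of any matrix with backward error $\varepsilon$ in $O(n^3\log^2(n/\varepsilon))$ operations with $O(\log(n/\varepsilon))$ bits of precision. Finally, shift rules of the classical local type are shown to need $\Omega(1/\delta)$ steps in the worst case.

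## 1 Introduction

We consider the shifted QR iteration [9,14] for an upper Hessenberg matrix $H\in\mathbb C^{n\times n}$,
$$
H_0=H,\qquad H_{j-1}-s_jI=Q_jR_j,\qquad H_j=R_jQ_j+s_jI .
$$
The shifts $s_j$ should quickly make a subdiagonal entry negligible, so that the eigenvalue problem splits. It is a long-standing problem to find an inexpensive strategy which provably does this for every matrix; see [2] for its history. In this work such a strategy is constructed.

**Overview of earlier results.** For Hermitian matrices, global convergence was proven by Wilkinson [16], and a linear rate is established in [11]. Unitary matrices are treated in [7]. For general matrices the standard shifts can fail [5,6], and implementations resort to heuristic exceptional shifts.

The strongest general results known to us are due to Banks, Garza-Vargas and Srivastava [2,3,4]. Let $\kappa_V(H)$ be the smallest condition number of an eigenvector matrix of $H$, with $\kappa_V(H)=\infty$ if $H$ is defective. Given a bound $K\ge\kappa_V(H)$, the strategy of [2] uses shift polynomials of degree $k=O(\log K\log\log K)$. It produces a subdiagonal entry of relative size $\delta$ in $O(\log(1/\delta))$ iterations. Each iteration needs approximate Ritz values and $O(\log k)$ trial steps of degree $k$. The work thus corresponds to
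$$
O\big(\log(1/\delta)\,\log K\,(\log\log K)^2\big) \tag{1.1}
$$
single-shift steps. This bound is not uniform in $H$, and it is void for defective matrices. An arbitrary matrix is first replaced by a random perturbation, for which $K$ is polynomial in $n/\delta$ with high probability [1].

In the finite precision analysis [3], the number of bits contains the degree $k$ as a factor. For backward error $\varepsilon$ and arbitrary input it is therefore at least of order $\log^2(n/\varepsilon)$. The spectral bisection method of [1] runs in nearly matrix multiplication time and is proven to work with $O(\log^4(n/\varepsilon)\log n)$ bits.

Our starting point is an idea from a different area. Jawecki, Auzinger and Koch [13], building on Saad [15] and others, bound the error of Krylov approximations to the matrix exponential through the defect. The defect is a multiple of one unit vector, and the factor is a product of subdiagonal entries times a divided difference. Eigenvectors never enter. We apply this idea to the resolvent. In [13] the operator which maps defect to error is a contraction by assumption. Here it may be arbitrarily large, but its effect on that one vector is measured exactly by one further QR step.

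Other ingredients are also borrowed. Repeated shifts on a finite net are used in [4] to estimate distances to the spectrum, with an accuracy depending on $\kappa_V$. Searching by subdivision of squares goes back to Weyl [17], and it is combined with contour integrals of the resolvent in [12].

**Overview of this paper.** In Section 2 we associate two Krylov approximations with a sequence of QR steps and represent their errors by defects. In Section 3 the strategy is defined, and its convergence in $O(\log^2(1/\delta))$ steps is proven (Theorem 1). As in [2], the strategy makes trial steps whose results may be discarded. All of them are counted.

In Section 4 the bound (1.1) is improved to $O(\log(2/\delta)\log(2\min\{\kappa_V,1/\delta\}))$, with no knowledge of $\kappa_V$ required (Theorem 2), and round-off is analyzed (Theorem 3). Section 5 covers real double shifts (Theorem 4), and Section 6 the complete Schur form (Theorem 5). In Section 7 an example shows that local shift rules without trial steps admit no comparable bound.

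## 2 Problem setting, QR steps, and defect-based representation of the resolvent

Let $H\in\mathbb C^{n\times n}$, $n\ge2$, be upper Hessenberg and scaled such that $\|H\|\le1$. Norms are Euclidean or spectral. We assume that $H$ is unreduced, i.e., no subdiagonal entry vanishes, since otherwise the problem already splits. We fix a tolerance $\delta\in(0,1)$ and write
$$
L=\lceil\log_2(1/\delta)\rceil .
$$
Arithmetic is exact unless stated otherwise.

**The defect of a QR step.** A step with shift $s$ from an unreduced Hessenberg matrix $G$ is given by
$$
G-sI=QR,\qquad G^+=RQ+sI=Q^*GQ,
$$
where $R$ has nonnegative diagonal. It costs $O(n^2)$ operations. We call
$$
\tau(G,s)=r_{nn}
$$
the *defect* of the step. The first $n-1$ columns of $G-sI$ are independent. Hence $G^+$ is Hessenberg, and the defect vanishes exactly if $s$ is an eigenvalue. If it does not vanish, $G^+=RGR^{-1}$ is again unreduced.

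Every iterate has the form $G=U^*HU$, where $U$ is the product of the preceding factors $Q$. We attach to it the unit row vector $v(G)=e_n^*U^*$. These vectors are only needed for the analysis. The following relation to inverse iteration is classical.

**Proposition 1.** *With $\tau=\tau(G,s)$,*
$$
v(G^+)(H-sI)=\tau\,v(G),\qquad |g^+_{n,n-1}|\le\tau\le1+|s| . \tag{2.1}
$$
*If $\tau>0$, then $\|v(G)(sI-H)^{-1}\|=1/\tau$.*

*Proof.* We have $v(G^+)(H-sI)=e_n^*Q^*(G-sI)U^*=e_n^*RU^*=\tau\,v(G)$. This also gives the upper bound for $\tau$ and the last assertion. The last row of $G^+-sI$ equals $\tau e_n^*Q$, which has norm $\tau$. ∎

**Runs.** Fix an integer $m\ge16$ and put
$$
\omega=2^{-m/4}.
$$
A *run* from $G_0$ with shift $z$ and radius $\rho>0$ consists of consecutive steps $G_0\to G_1\to\cdots$, all with shift $z$. We denote their defects by $\tau_1,\tau_2,\dots$ and set
$$
v_i=v(G_i),\qquad \gamma_0=1,\qquad \gamma_i=\tau_1\cdots\tau_i .
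$$
The run ends at the first index $j\le m$ for which
$$
\gamma_j\le\omega\rho^j, \tag{2.2}
$$
and it is then called *successful*. If there is no such index, it ends after $m$ steps and is *unsuccessful*.

In a successful run we have $\gamma_i>\omega\rho^i$ for $0\le i<j$. Therefore
$$
\gamma_j/\gamma_i\le\rho^{\,j-i}\quad(0\le i\le j),\qquad \tau_j<\rho . \tag{2.3}
$$

**Krylov approximations to the resolvent.** For an iterate $G$ let
$$
u=v(G),\qquad F(\zeta)=u(\zeta I-H)^{-1}.
$$
A run which ends at $G$ gives an approximation to $F$ away from its shift. A run which starts at $G$ gives an approximation near its shift.

**Proposition 2 (Error representation).** *Let $\zeta$ not be an eigenvalue of $H$, and consider runs with positive defects.*

*(a) Let $G=G_j$ be the last iterate of a run with shift $z\ne\zeta$. Then*
$$
S(\zeta)=\sum_{i=0}^{j-1}\frac{\gamma_j}{\gamma_{j-i}}\,\frac{v_{j-i}}{(\zeta-z)^{i+1}}
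\quad\text{satisfies}\quad
\|F(\zeta)-S(\zeta)\|=\frac{\gamma_j}{|\zeta-z|^j}\,\frac1{\tau(G_0,\zeta)} . \tag{2.4}
$$

*(b) Let $G=G_0$ be the first iterate of a run of $m$ steps with shift $w$. Then*
$$
P_w(\zeta)=-\sum_{i=1}^{m}\frac{(\zeta-w)^{i-1}}{\gamma_i}\,v_i
\quad\text{satisfies}\quad
\|F(\zeta)-P_w(\zeta)\|=\frac{|\zeta-w|^m}{\gamma_m}\,\frac1{\tau(G_m,\zeta)} . \tag{2.5}
$$

*Proof.* In case (a), (2.1) gives $v_i(\zeta I-H)=(\zeta-z)v_i-\tau_iv_{i-1}$. In case (b) the same holds with $w$ in place of $z$. The sums therefore telescope:
$$
u-S(\zeta)(\zeta I-H)=\frac{\gamma_j}{(\zeta-z)^j}\,v_0,\qquad
u-P_w(\zeta)(\zeta I-H)=\frac{(\zeta-w)^m}{\gamma_m}\,v_m . \tag{2.6}
$$
Multiply by $(\zeta I-H)^{-1}$ and apply the last assertion of Proposition 1. ∎

*Remark 1.* The first identity in (2.6) is the resolvent version of the defect formula in [13]. The matrix $V$ with rows $v_j,\dots,v_1$ satisfies the Krylov identity $VH=TV+\tau_1e_jv_0$, where $T$ is bidiagonal with diagonal entries $z$ and superdiagonal $\tau_j,\dots,\tau_2$. For $f(x)=(\zeta-x)^{-1}$ we have $S(\zeta)=e_1^*f(T)V$. The scalar factor of the defect is $\tau_1e_1^*f(T)e_j=\gamma_j\,f[z,\dots,z]$, with a $j$-fold node.

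## 3 A globally convergent shift strategy

**Cells and quadrature nodes.** For a shift $z$ and a radius $\rho$, let $\Omega$ be the closed axis-parallel square with center $z$ and side $2\rho$. We divide it into 16 square *cells* $\Omega_w$ of side $\rho/2$, with centers
$$
w=z+\tfrac{\rho}{4}(a+\mathrm ib),\qquad a,b\in\{\pm1,\pm3\}.
$$
Then
$$
|\zeta-z|\ge\rho\ \text{ on }\partial\Omega,\qquad
|\zeta-w|\le2^{-1/2}\,\frac\rho2\ \text{ on }\Omega_w . \tag{3.1}
$$

The *nodes* of a cell edge with endpoints $\alpha,\beta$ are the $2m$ Chebyshev points
$$
\frac{\alpha+\beta}2+\frac{\beta-\alpha}2\cos\frac{(2l-1)\pi}{4m},\qquad l=1,\dots,2m .
$$
The interpolatory quadrature rule for these points is exact for polynomials of degree less than $2m$. On $[-1,1]$ its weights are symmetric and positive [8].

For a union $\Gamma$ of oriented edges, let $I_\Gamma f$ be the resulting approximation to $\int_\Gamma f\,\mathrm d\zeta$. Reversing an edge changes the sign of its contribution, and
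$$
\|I_\Gamma f\|\le\operatorname{length}(\Gamma)\,\max_{\text{nodes }\zeta}\|f(\zeta)\| . \tag{3.2}
$$

**The strategy.** As soon as any QR step has a defect $\le\delta$, the procedure *stops* and returns the result of that step. Until then it proceeds as follows.

1. Perform the run from $H$ with shift $0$ and radius $2$, and call it the *current run*. It is successful, because its defects are at most $1$.
2. Let the current run have shift $z$, radius $\rho$, first iterate $G^-$ and last iterate $G$. For each of the 16 centers $w$, perform the run from $G$ with shift $w$ and radius $\rho/2$. The first of these runs which is successful becomes the current run, and Step 2 is repeated. If none is successful, go to Step 3.
3. Perform the following single steps, called *probes*:
   - from $G^-$, one step with each node of $\partial\Omega$ as the shift;
   - for each $w$, from the last iterate of the run with shift $w$, one step with each node of $\partial\Omega_w$ as the shift.

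All decisions depend on the numbers $r_{nn}$ only. The central observation is that failure of Step 2 forces a very small defect in Step 3.

**Proposition 3.** *If Step 3 is reached, at least one of the probes has a defect $\le7\omega\rho$.*

*Proof.* Let $\tau_*$ be the smallest defect of all the probes. We may assume $\tau_*>0$, so that no node is an eigenvalue. Let $u=v(G)$. Let $S$ belong to the current run and $P_w$ to the unsuccessful run with shift $w$, as in Proposition 2. All boundaries are oriented counterclockwise.

*The cells.* An unsuccessful run has $\gamma_m>\omega(\rho/2)^m$. By (2.5) and (3.1), at the nodes of $\partial\Omega_w$,
$$
\|F-P_w\|\le\frac{2^{-m/2}}{\omega\,\tau_*}=\frac{\omega}{\tau_*}.
$$
Since $P_w$ is a polynomial of degree less than $m$, we have $I_{\partial\Omega_w}P_w=0$. The contributions of interior edges to $\sum_wI_{\partial\Omega_w}F$ cancel, as in Goursat's proof of Cauchy's theorem. Each cell has perimeter $2\rho$, so (3.2) gives
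$$
\|I_{\partial\Omega}F\|=\Big\|\sum_wI_{\partial\Omega_w}(F-P_w)\Big\|\le\frac{32\rho\,\omega}{\tau_*}. \tag{3.3}
$$

*The outer boundary.* By (2.2), (2.4) and (3.1), $\|F-S\|\le\omega/\tau_*$ at the nodes of $\partial\Omega$. This curve has length $8\rho$. Together with (3.3) we obtain
$$
\|I_{\partial\Omega}S\|\le\frac{40\rho\,\omega}{\tau_*}. \tag{3.4}
$$

*The quadrature error for $S$.* The only pole of $S$ is $z$, with residue $u$. Thus $\int_{\partial\Omega}S\,\mathrm d\zeta=2\pi\mathrm i\,u$.

Let $\zeta_0$ be the midpoint of a cell edge contained in $\partial\Omega$. For $|\zeta-\zeta_0|\le\rho/2$ we have $|\zeta-z|\ge\rho/2$, and (2.3) yields
$$
\|S(\zeta)\|\le\sum_{i=0}^{j-1}\rho^i\,(2/\rho)^{i+1}\le 2^{m+1}/\rho .
$$
On the edge itself, $|\zeta-\zeta_0|\le\rho/4$. By Cauchy's estimates, $S$ differs there from its Taylor polynomial of degree $2m-1$ about $\zeta_0$ by at most
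$$
\frac{2^{m+1}}\rho\sum_{l\ge2m}2^{-l}=\frac{2^{2-m}}\rho .
$$
The rule is exact for this polynomial. Summing over the edges, we find
$$
\|I_{\partial\Omega}S-2\pi\mathrm i\,u\|\le2\cdot8\rho\cdot2^{2-m}/\rho=2^{6-m}\le2^{-10}.
$$
Hence $\|I_{\partial\Omega}S\|\ge6$, and (3.4) implies $\tau_*\le7\omega\rho$. ∎

**Theorem 1 (Global convergence).** *Let $H$ be any unreduced upper Hessenberg matrix with $\|H\|\le1$, and choose $m=4(L+4)$. Then the strategy stops and returns a QR iterate $G$ of $H$ with*
$$
|g_{n,n-1}|\le\delta .
$$
*The total number of QR steps, including unsuccessful runs and probes, is at most $64(L+8)^2$.*

*Proof.* Whenever Step 2 is entered, the procedure has not yet stopped. By (2.3), the last defect of the current run then satisfies
$$
\delta<\tau_j<\rho . \tag{3.5}
$$
The radii are $2,1,\frac12,\dots$, and $\delta\ge2^{-L}$. So Step 2 is entered at most $L+1$ times.

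Step 1 takes at most $m$ steps, and each pass of Step 2 at most $16m$. Step 3 involves $16+64$ edges with $2m$ nodes each. For any $m\ge16$ the total is therefore at most
$$
m+16m(L+1)+160m\le16m(L+12). \tag{3.6}
$$
For $m=4(L+4)$ this does not exceed $64(L+8)^2$.

If the procedure has not stopped earlier, it reaches Step 3. Since $\rho\le2$ and $\omega\le\delta/16$, Proposition 3 provides a probe with defect at most $14\omega<\delta$. Thus the procedure stops in every case, and (2.1) bounds the subdiagonal entry. ∎

*Remark 2.* The strategy can serve as a safeguard for any other one. If steps of the two are alternated on separate copies of $H$, deflation occurs within twice the smaller of the two step counts.

## 4 Diagonalizable matrices and round-off

For a matrix with moderate $\kappa_V$, shorter runs suffice and probes are not needed. We prove this for a perturbed form of (2.1), which will also cover round-off.

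**Proposition 4.** *Let $9\omega\,\kappa_V(H)\le1$. Assume that unit row vectors $v(G)$ are attached to the iterates such that every step in every run satisfies*
$$
\|v(G^+)(H-sI)-\theta\,\tau\,v(G)\|\le\eta,\qquad \eta\le\omega^2\delta/7, \tag{4.1}
$$
*for some $\theta$ with $|\theta|=1$. Here $\tau$ is the value used as the defect of that step. Then Step 3 is never reached.*

*Proof.* Suppose that all 16 runs in a pass of Step 2 are unsuccessful. Let $u=v(G)$, and recall that $\rho>\delta$ by (3.5).

Write $H=XDX^{-1}$ with $D$ diagonal, $\|X\|=1$ and $\|X^{-1}\|=\kappa_V(H)$. Assign each eigenvalue in $\Omega$ to one cell containing it, and collect the other eigenvalues in a seventeenth group. Let $\Pi$ be the coordinate projector of one group. We show that
$$
\|uX\Pi\|\le2\omega . \tag{4.2}
$$
Along a run we write $a_i=\|v_iX\Pi\|\le1$.

For the group outside $\Omega$ we use the current run. Its eigenvalues satisfy $|\lambda-z|\ge\rho$, so (4.1) gives $\rho\,a_i\le\tau_ia_{i-1}+\eta$. With (2.2), (2.3) and $m\omega\le1$,
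$$
\|uX\Pi\|=a_j\le\frac{\gamma_j}{\rho^j}+\frac\eta\rho\sum_{i=1}^j\frac{\gamma_j}{\gamma_i\,\rho^{\,j-i}}
\le\omega+\frac{m\eta}\rho\le2\omega .
$$

For the group of the cell $\Omega_w$ we use the run with shift $w$. With $h=2^{-1/2}\rho/2$, (3.1) and (4.1) give $\tau_ia_{i-1}\le h\,a_i+\eta$. Since $\gamma_i>\omega(\rho/2)^i$ for all $i\le m$,
$$
\|uX\Pi\|=a_0\le\frac{h^m}{\gamma_m}+\eta\sum_{i=1}^m\frac{h^{i-1}}{\gamma_i}
\le\omega+\frac{2\eta}{\omega\rho}\sum_{l\ge0}2^{-l/2}
\le\omega+\frac{7\eta}{\omega\rho}\le2\omega .
$$

This proves (4.2). Summing squares over the groups, we obtain
$$
1/\kappa_V(H)\le\|uX\|\le2\sqrt{17}\,\omega<9\omega,
$$
contrary to the assumption. ∎

**Theorem 2 (Adaptive run length).** *Let $H$ be as in Theorem 1. Apply the strategy with $m=16,32,64,\dots$, starting again from $H$ whenever Step 3 is completed without stopping. Then an iterate with $|g_{n,n-1}|\le\delta$ is obtained after a total of at most*
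$$
256\,(L+12)\,\log_2\!\big(14\min\{\kappa_V(H),1/\delta\}\big)
$$
*QR steps.*

*Proof.* Let $b$ denote the logarithm in this bound. An attempt with $m\ge4b$ has $14\omega\le\delta$ or $9\omega\,\kappa_V(H)\le1$. In the first case it stops by Proposition 3. In the second case it stops by Proposition 4 with $\eta=0$, since Step 2 is entered at most $L+1$ times.

The last value of $m$ is thus at most $8b$, and the values used sum to at most $16b$. Now apply (3.6). ∎

In particular, $O(\log(2/\delta))$ steps suffice for normal matrices.

**Floating-point arithmetic.** We use the standard model of binary arithmetic with unit round-off $\epsilon_M$, without underflow or overflow. A QR step implemented by Givens rotations is backward stable in the following sense; see [10, Sections 3.6 and 19.6]. For the computed Hessenberg matrix $G^+$ and the computed defect $\tau=|r_{nn}|$, there are a unitary $Q$ and a number $\theta$ with $|\theta|=1$ such that
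$$
\|G^+-Q^*GQ\|\le\nu(\|G\|+|s|),\qquad
\|e_n^*Q^*(G-sI)-\theta\tau e_n^*\|\le\nu(\|G\|+|s|). \tag{4.3}
$$
Here $\nu=c\,n^{3/2}\epsilon_M$ with an absolute constant $c\ge1$. This does not require $G$ to be unreduced.

The test (2.2) is carried out by accumulating the product of the factors $\tau_i/\rho$. Rounding in this product amounts to relative changes of size $\epsilon_M$ in the $\tau_i$, which we absorb in $c$. Since rounding is monotone, success still implies that the last computed defect is below $\rho$. Thus the conclusion $\rho>\delta$ of (3.5) remains valid.

**Theorem 3 (Convergence in finite precision).** *Let $H$ be upper Hessenberg with $\|H\|\le1$ and $\kappa_V(H)\le K$. Choose $m=4\lceil\log_2(9K)\rceil$, put $N=m(L+2)$, and assume*
$$
\nu\le\frac{\omega^2\delta}{49N}. \tag{4.4}
$$
*Then the strategy, executed in floating-point arithmetic, stops within $16N$ steps. It returns a Hessenberg matrix $G$ with $|g_{n,n-1}|\le2\delta$ which is unitarily similar to $H+E$, where $\|E\|\le\delta$.*

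Since $\omega>1/(18K)$, condition (4.4) is met with
$$
\log_2(1/\delta)+2\log_2K+\tfrac32\log_2n+\log_2N+O(1)
$$
bits of precision.

*Proof.* The shifts of the runs satisfy $|s|\le\frac{3\sqrt2}4(2+1+\frac12+\cdots)<5$. Their real and imaginary parts are multiples of $2^{-L-1}$, so under (4.4) they are represented exactly.

Every iterate in a run is reached from $H$ by some number $i\le N$ of steps. Let $U$ be the product of the corresponding unitary matrices in (4.3). Induction on $i$ gives
$$
G=U^*(H+E)U,\qquad \|E\|\le7\nu i,\qquad\|G\|\le2 .
$$
With $v(G)=e_n^*U^*$, the computation in Proposition 1 now yields (4.1) with $\eta=7\nu N\le\omega^2\delta/7$.

The defects in Step 1 are at most $1+\eta$, so the first run is successful. By Proposition 4, Step 3 is never reached. The procedure therefore stops within $L+1$ passes of Step 2, that is, within $16N$ steps. For the final step, (4.3) gives $\|e_n^*(G^+-sI)\|\le\tau+14\nu\le2\delta$. ∎

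## 5 Double shifts for real matrices

Let $H$ be real and $n\ge3$, and return to exact arithmetic. Put $p_s(x)=(x-s)(x-\bar s)$. A Francis double step [9] from a real unreduced $G$ produces a real orthogonal $Q$ such that $G^+=Q^TGQ$ is Hessenberg and $R=Q^Tp_s(G)$ is upper triangular. We normalize $r_{nn}\ge0$ and again call $\tau=r_{nn}$ the defect.

From $G^+R=RG$ we have $g^+_{i+1,i}\,r_{ii}=r_{i+1,i+1}\,g_{i+1,i}$. Hence $\tau>0$ holds exactly if $R$ is nonsingular, and then $G^+$ is unreduced. The proof of Proposition 1, with the last row of $p_s(G^+)=RQ$, gives
$$
v(G^+)\,p_s(H)=\tau\,v(G),\qquad |g^+_{n,n-1}\,g^+_{n-1,n-2}|\le\tau . \tag{5.1}
$$
For $\tau>0$ it follows that
$$
\|v(G)(sI-H)^{-1}\|\le(1+|s|)/\tau . \tag{5.2}
$$

To describe the level sets of $p_z$, let $\mu(z,\rho)=\rho\max\{\rho,|\operatorname{Im}z|\}$. Suppose that $\zeta$ has distance $d$ from the nearer of the points $z,\bar z$. Its distance from the other one lies between $\max\{d,|\operatorname{Im}z|\}$ and $d+2|\operatorname{Im}z|$. Therefore
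$$
\mu(z,d)\le|p_z(\zeta)|\le3\mu(z,d). \tag{5.3}
$$
We also note that $t^2\mu(z,\rho)\le\mu(z,t\rho)\le t\,\mu(z,\rho)$ for $0\le t\le1$.

**The real strategy.** All steps are now double steps, and three changes are made.

- The procedure stops at a defect $\le\delta^2$.
- The test (2.2) is replaced by $\gamma_j\le\omega\,\mu(z,\rho)^j$.
- The cells are the closed squares of the grid $\frac\rho8(\mathbb Z+\mathrm i\mathbb Z)$ which meet one of the closed discs of radius $\rho$ about $z$ and $\bar z$. Their union is $\Omega$.

There are at most $2\cdot18^2=648$ cells, and both discs lie in the interior of $\Omega$.

**Theorem 4 (Global convergence in real arithmetic).** *Let $H$ be any real unreduced upper Hessenberg matrix with $\|H\|\le1$, and choose $m=8L+44$. After $O(\log^2(2/\delta))$ double steps, with an absolute constant, the real strategy returns an iterate with*
$$
\min\{|g_{n,n-1}|,\ |g_{n-1,n-2}|\}\le\delta .
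$$

*Proof.* The first run is successful because its defects are at most $1$. Points of $\Omega$ have modulus at most $|z|+1.18\rho$, so all shifts and nodes have modulus less than $5$.

Write $\mu=\mu(z,\rho)$. The inequalities (2.3) hold with $\mu$ in place of $\rho$. Whenever Step 2 is entered, we thus have $\delta^2<\mu\le5\rho$. So there are $O(L)$ passes with $O(m)$ steps each, and $O(m)$ probes. By (5.1), it remains to show that the smallest probe defect $\tau_*$ is at most $\delta^2$ if Step 3 is reached. Assume $\tau_*>0$.

Let $M_s(\zeta)=H+(\zeta-2\operatorname{Re}s)I$, so that $M_s(\zeta)(\zeta I-H)=p_s(\zeta)I-p_s(H)$. With the data of the respective runs, define
$$
S(\zeta)=\sum_{i=0}^{j-1}\frac{\gamma_j}{\gamma_{j-i}}\,\frac{v_{j-i}M_z(\zeta)}{p_z(\zeta)^{i+1}},\qquad
P_w(\zeta)=-\sum_{i=1}^m\frac{p_w(\zeta)^{i-1}}{\gamma_i}\,v_iM_w(\zeta).
$$
The identities (2.6) hold with $p_z(\zeta)$ and $p_w(\zeta)$ in place of $\zeta-z$ and $\zeta-w$. By (5.3),
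$$
|p_z|\ge\mu\ \text{ on }\partial\Omega,\qquad
|p_w|\le\tfrac{3\sqrt2}8\,\mu(w,\rho/2)\le2^{-1/2}\mu(w,\rho/2)\ \text{ on }\Omega_w .
$$
With (5.2), both $\|F-S\|$ and $\|F-P_w\|$ are at most $6\omega/\tau_*$ at the respective nodes.

The degree of $P_w$ is less than $2m$. The cell boundaries have total length at most $324\rho$, which also bounds the length of $\partial\Omega$. The argument leading to (3.4) gives
$$
\|I_{\partial\Omega}S\|\le648\rho\cdot6\omega/\tau_*\le7776\,\omega/\tau_* . \tag{5.4}
$$

The poles of $S$ lie in the interior of $\Omega$, and $S(\zeta)=u/\zeta+O(\zeta^{-2})$ at infinity. Hence $\int_{\partial\Omega}S\,\mathrm d\zeta=2\pi\mathrm i\,u$.

Within distance $\rho/2$ of the midpoint of a boundary edge we have $|p_z|\ge\mu/4$ and $\|M_z\|\le17$. Since $\mu\ge\rho^2$, this gives $\|S\|\le23\cdot4^m/\rho^2$. The edge has half-length $\rho/16$, so on it the Taylor remainder after degree $2m-1$ is at most $27\cdot16^{-m}/\rho^2$. The total quadrature error is at most
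$$
2\cdot324\cdot27\cdot16^{-m}/\rho\le10^5\cdot16^{-m}/\delta^2<\tfrac14 .
$$
Thus $\|I_{\partial\Omega}S\|\ge6$, and (5.4) yields $\tau_*\le1296\,\omega$. Since $\omega\le\delta^2/2048$, the proof is complete. ∎

## 6 The QR iteration as a Schur form solver

We now combine the complex strategy with deflation. For the floating-point statement we use the following result of Banks, Garza-Vargas, Kulkarni and Srivastava.

**Proposition 5** (see [1, Theorem 1.4]). *Let $A\in\mathbb C^{n\times n}$ with $\|A\|\le1$, and let $0<\sigma<1/2$. Let $W$ have independent centered complex Gaussian entries of variance $1/n$. With probability at least $1-12/n$, we have $\|W\|\le4$ and $\kappa_V(A+\sigma W)\le n^2/\sigma$, and the eigenvalues of $A+\sigma W$ have mutual distances at least $\sigma^4/n^5$.*

We assume that Gaussian samples are available, rounded to working precision.

**Theorem 5 (Schur form).** *Let $A\in\mathbb C^{n\times n}$ with $\|A\|\le1$, and let $0<\varepsilon<1/2$. Hessenberg reduction followed by QR steps and deflations yields, in $O(n^3\log^2(n/\varepsilon))$ operations, an upper triangular $T$ such that*
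$$
\|A-UTU^*\|\le\varepsilon\quad\text{for some unitary }U .
$$
*This holds*

*(a) deterministically, in exact arithmetic with the Chebyshev points as precomputed constants;*

*(b) with probability at least $1-12/n$, after a Gaussian perturbation of $A$, in floating-point arithmetic with $O(\log(n/\varepsilon))$ bits.*

*Proof.* (a) Apply Theorem 1 with $\delta=\varepsilon/n$ to an unreduced diagonal block, set its last subdiagonal entry to zero, and repeat. All these blocks have norm at most one. At most $n-1$ entries are set to zero, each after $O(\log^2(n/\varepsilon))$ steps of cost $O(n^2)$.

(b) Let $\sigma=\varepsilon/8$ and $B=(A+\sigma W)/2$, and assume the event in Proposition 5. Then $\|B\|\le5/8$ and $\kappa_V(B)\le\kappa:=n^2/\sigma$. The eigenvalues of $B$ are separated by at least $g:=\sigma^4/(2n^5)$. Put $\beta=g/(4\kappa)$, and note that $\beta\le\varepsilon/4$.

We first check by a standard argument, cf. [1,3], that deflation preserves good conditioning. On the circle of radius $g/2$ about an eigenvalue of $B$, the resolvent of $B$ has norm at most $2\kappa/g$. For $\|E\|\le\beta$, the resolvent of $B+E$ therefore has norm at most $4\kappa/g$ there. By continuity each circle encloses exactly one eigenvalue of $B+E$. The contour integral bounds its spectral projector by $2\kappa$.

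Suppose that $B+E$ is unitarily similar to a block upper triangular matrix with leading block $H$. Then $\|H\|\le1$. The spectral projectors of $H$ are leading blocks of those of the whole matrix, so their norms are at most $2\kappa$. If $X$ consists of unit eigenvectors of $H$, these norms are the row norms of $X^{-1}$. Hence
$$
\kappa_V(H)\le\|X\|_F\,\|X^{-1}\|_F\le K:=2n\kappa .
$$

Now reduce $B$ to Hessenberg form. Apply Theorem 3 with this $K$ and $\delta=\beta/(8n)$ to the leading blocks of order $n,n-1,\dots,2$ in turn. After each application, apply the retained rotations to the off-diagonal block and set the small subdiagonal entry to zero.

Take $\epsilon_M$ to be a sufficiently high fixed power of $\varepsilon/n$. Then (4.4) holds. By the backward stability of Householder and Givens transformations [10, Chapter 19], forming and reducing $B$ contributes a backward error of at most $\beta/2$. Each deflation, including round-off in its at most $N$ retained steps, contributes at most $4\delta$. The accumulated error never exceeds $\beta/2+4n\delta=\beta$. By induction, every block therefore satisfies the assumptions of Theorem 3.

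Let $T$ be twice the final triangular matrix. Its backward error with respect to $A$ is at most $2\beta+4\sigma\le\varepsilon$. Both $m$ and $L$ are $O(\log(n/\varepsilon))$, which gives the operation count. ∎

## 7 An example: stagnation of local shift rules

Classical strategies read their shifts from the lower right corner and keep every step. To describe them, fix $k\ge1$ and $C\ge1$. Let $B_j$ be the trailing $k\times k$ block of $H_j$, and let $D_j$ be the diagonal part of $B_j$. We call a shift rule *local* if $s_{j+1}$ is a function of $B_0,\dots,B_j$ and
$$
|s_{j+1}|\le\max_{i\le j}\big(\|D_i\|+C\,\|B_i-D_i\|\big). \tag{7.1}
$$
This includes the Rayleigh and Wilkinson shifts. It includes Francis and higher-degree Ritz shifts, applied as consecutive single steps. It also allows any deterministic schedule of exceptional shifts such as $h_{nn}+c\,|h_{n,n-1}|$ with bounded $c$.

The following example modifies the familiar cyclic permutation matrix by storing the future shifts on its diagonal.

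**Proposition 6.** *For every local rule and every $J\ge1$ there is an unreduced Hessenberg matrix $H$ of order $J+k$, with $\|H\|\le1$, such that all subdiagonal entries of $H_0,\dots,H_J$ equal $1/(1+CJ)$.*

*Proof.* Let $n=J+k$ and $b=1/(1+CJ)$. Let $Z$ be the cyclic shift, with $Ze_i=e_{i+1}$ for $i<n$ and $Ze_n=e_1$. For $G=\operatorname{diag}(d_1,\dots,d_n)+bZ$, the matrix $Z^*(G-d_1I)$ is upper bidiagonal with diagonal entries $b$. Thus the step with shift $d_1$ has $Q=Z$, and
$$
G^+=\operatorname{diag}(d_2,\dots,d_n,d_1)+bZ . \tag{7.2}
$$

Define $s_1,\dots,s_J$ recursively. Given $s_1,\dots,s_j$, let $B_j$ be lower bidiagonal with subdiagonal entries $b$. Its diagonal consists of the last $k$ terms of the sequence formed by $k$ zeros followed by $s_1,\dots,s_j$. Let $s_{j+1}$ be the shift which the rule assigns to $B_0,\dots,B_j$. By (7.1) and induction, $|s_j|\le Cbj$.

Put $H=\operatorname{diag}(s_1,\dots,s_J,0,\dots,0)+bZ$. Then $\|H\|\le CbJ+b=1$. By (7.2) and induction, $H_j$ has the trailing block $B_j$ and, for $j<J$, the first diagonal entry $s_{j+1}$. Each of the first $J$ steps is therefore of the form (7.2), and the subdiagonal is unchanged. ∎

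Consequently, any bound for a local rule which is independent of $n$ must be $\Omega(1/\delta)$.

## 8 Summary and outlook

We have constructed a deterministic shift strategy for which the Hessenberg QR iteration reaches deflation on every matrix in $O(\log^2(1/\delta))$ steps, in complex or real exact arithmetic. Computable defects take the place of assumptions on the eigenvectors. Either a run halves the search radius, or Cauchy's theorem forces one of the probes to deflate. After a random perturbation, the complex strategy computes a Schur form with a logarithmic number of bits.

The constants are worst-case bounds, and no claim is made that the strategy is faster than standard shifts on typical matrices. Two questions are not settled here. We do not know whether the exponent 2 in Theorem 1 is optimal. Also, Proposition 3 uses exact arithmetic, so a deterministic floating-point guarantee without a bound on $\kappa_V$ would need a further argument.
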